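\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\secref#1{\S\ref{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}
\def\A{{\mathbb A}} \def\C{{\mathbb C}} \def\F{{\mathbb F}}
\def\N{{\mathbb N}} \def\Q{{\mathbb Q}} \def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}} \def\cD{{\mathcal D}} \def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}} \def\cM{{\mathcal M}} \def\cN{{\mathcal N}}
\def\cO{{\mathcal O}} \def\cR{{\mathcal R}}
\def\fa{{\mathfrak a}} \def\fo{{\mathfrak o}}
\def\fp{{\mathfrak p}} \def\fq{{\mathfrak q}}
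\def\bd{{\mathbf d}} \def\bL{{\mathbf L}}

\begin{document}

\title{Multiplicity estimates for partial differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We study the order to which a polynomial in a solution of a system
  of algebraic partial differential equations, and in its derivatives,
  can vanish along a hypersurface. For ordinary differential equations
  this question is answered by the multiplicity estimates of
  Nesterenko and Gabrielov. Their proofs require a finite-dimensional
  phase space.

  We prove the corresponding estimate for arbitrary polynomial
  evolution equations, in any number of variables: a polynomial of
  degree $d$ in $N$ derivatives of the solution vanishes either
  identically or to order $O(d^N)$, uniformly in the Cauchy data. More
  generally we treat any system, along a possibly singular
  hypersurface, whose linearization has finitely many resonances. The
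  dependence on the degrees and on the largest resonance is optimal.
  As applications we obtain polynomial bounds for multiplicities at a
  point and polynomial Bernstein inequalities.
\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be a field of characteristic zero with commuting derivations
$\partial_1,\ldots,\partial_m$, for instance the field of meromorphic
germs in $x=(x_1,\ldots,x_m)$. These derivations act on $L[[t]]$
coefficientwise, and we put $\partial_0=t\,\partial/\partial t$.
Consider a system
\begin{equation}\label{eq:system}
  F_1=\cdots=F_p=0
\end{equation}
in the unknowns $u_1,\ldots,u_n$, where each $F_i$ is a
\emph{differential polynomial}: a polynomial over $L$ in $t$ and in
the derivatives $u_{j,\alpha}=\partial^\alpha u_j$,
$\alpha\in\Z_{\ge0}^{m+1}$. Equations written with
$\partial/\partial t$ take this form after multiplication by a power
of $t$. The basic example is a system of evolution equations
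\begin{equation}\label{eq:evolution}
  \frac{\partial u_j}{\partial t}=\xi_j,\qquad j=1,\ldots,n,
\end{equation}
where the differential polynomials $\xi_j$ involve only the
derivations $\partial_1,\ldots,\partial_m$.

Let $\gamma\in L[[t]]^n$ be a solution. Fix differential polynomials
$y_1,\ldots,y_N$, for example $t$ and some of the $u_{j,\alpha}$, and
write
\[
  a=(y_1(\gamma),\ldots,y_N(\gamma))\in L[[t]]^N.
\]
Let $P\in L[Y_1,\ldots,Y_N]$ have degree at most $d$, where $d\ge1$.
The problem of \emph{multiplicity estimates} is the following:
\emph{if $P(a)$ is not zero, how large can $\ord_tP(a)$ be in terms of
  $d$?}

\begin{Rem}\label{rem:lower}
  An $h$-dimensional subspace of $L[[t]]$ contains a non-zero series
  of order at least $h-1$. Hence if $a$ has transcendence degree
  $\kappa$ over $L$, some $P$ satisfies
  $\binom{d+\kappa}{\kappa}-1\le\ord_tP(a)<\infty$. No estimate can
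  have an exponent smaller than $\kappa$.
\end{Rem}

For $m=0$ the system~\eqref{eq:evolution} is a polynomial vector
field, and estimates with the optimal exponent go back to Nesterenko
\cite{nes:nonlinear,nes:modular}. For $m\ge1$ it is a vector field on
an infinite-dimensional space. Each differentiation of $P$ brings in
new variables, and the induction on dimension which underlies the
known proofs does not end. To our knowledge no estimate polynomial in
$d$ was known in this case (see the appendix for a review). We show
that the optimal estimate holds.

We say that the data have \emph{format} $b$ if $m,n,p,N$ and the
orders and total degrees of the $F_i$ and the $y_j$ are all at most
$b$.

\begin{Thm}\label{thm:evolution}
  For every $b$ there is a constant $C$ with the following property.
  If $\gamma$ is any solution of an evolution
  system~\eqref{eq:evolution}, the data have format $b$, and
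  $P(a)\ne0$, then
  \[
    \ord_tP(a)\le C\,d^N.
  \]
\end{Thm}

The constant depends neither on $L$, nor on the coefficients, nor on
the Cauchy data $\gamma|_{t=0}$. The latter need not satisfy any
differential equation, and $\gamma$ need not converge.

\subsection{Resonances and estimates along singular hypersurfaces}
\label{sec:resonances}

For a general system~\eqref{eq:system} some hypothesis is needed. The
equation $t\,\partial u/\partial t=x\,\partial u/\partial x$ has the
solution $\gamma=\sum_j(xt)^{k_j}$ for every increasing sequence of
positive integers $k_j$. Subtracting a partial sum from $u$ gives a
polynomial of degree $k_j$ in $t,u$ which vanishes to order $k_{j+1}$.
So there is no estimate of any kind valid for all solutions. What goes
wrong is that $\gamma$ can be perturbed at every order in $t$.

Let $e_1,\ldots,e_n$ be formal symbols. The \emph{linearization} of a
differential polynomial $F$ at $\gamma$ is
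\[
  \ell_F=\sum_{j,\alpha}\frac{\partial F}{\partial u_{j,\alpha}}(\gamma)\,
  \partial^\alpha e_j .
\]
Let $\sigma(F)$ be the least order of its coefficients, and let
\[
  \ini(F)=\big(t^{-\sigma(F)}\ell_F\big)\big|_{t=0}
  =\sum_{j,\alpha}c_{j,\alpha}(F)\,\partial^\alpha e_j,
  \qquad c_{j,\alpha}(F)\in L.
\]
If $\ell_F=0$ we put $\sigma(F)=0$ and $\ini(F)=0$. A perturbation
$t^kw+O(t^{k+1})$ can solve the linearized system only if $w$ solves
the \emph{indicial system}
\begin{equation}\label{eq:indicial}
  \sum_{j,\alpha}c_{j,\alpha}(F_i)\,k^{\alpha_0}\,
  \partial_1^{\alpha_1}\cdots\partial_m^{\alpha_m}w_j=0,
  \qquad i=1,\ldots,p.
\end{equation}

\begin{Def}
  A positive integer $k$ is a \emph{resonance} of $\gamma$
  if~\eqref{eq:indicial} has a non-zero solution in some differential
  field extending $L$. We say that $\gamma$ is \emph{non-resonant
    beyond $\chi$}, for an integer $\chi\ge1$, if all resonances and
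  all the numbers $\sigma(F_i)$ are at most $\chi$.
\end{Def}

Such a $\chi$ exists exactly when there are finitely many resonances.
The system~\eqref{eq:evolution} corresponds to
$F_j=\partial_0u_j-t\xi_j$. Here $\sigma(F_j)=0$ and
$\ini(F_j)=\partial_0e_j$, so that every solution is non-resonant
beyond $1$. Singular examples are given in~\secref{sec:singular}.

Our main result allows a separate degree for each variable and takes
algebraic relations into account. Let $\bd=(d_1,\ldots,d_N)$ be
positive integers. For an irreducible variety $Z\subset\A^N$, let
$\deg_\bd Z$ be the degree of $Z$ in the embedding given by the
non-constant monomials of degree at most $d_i$ in each $Y_i$. Thus
$\deg_\bd\A^N=N!\,d_1\cdots d_N$.

\begin{Thm}\label{thm:main}
  For every $b$ there is a constant $C$ with the following property.
  Suppose that the data have format $b$ and that $\gamma$ is
  non-resonant beyond $\chi$. Let $Z\subset\A^N$ be an irreducible
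  variety over $L$ containing $a$. If $\deg_{Y_i}P\le d_i$ for all $i$
  and $P(a)\neq0$, then
  \[
    \ord_tP(a)\le C\,\chi\,\deg_\bd Z.
  \]
\end{Thm}

Theorem~\ref{thm:evolution} is the case $\chi=1$, $Z=\A^N$. We may
instead take for $Z$ the Zariski closure of $a$. Since
$\deg_{(d,\ldots,d)}Z=d^{\dim Z}\deg_{(1,\ldots,1)}Z$, we obtain the
following.

\begin{Cor}\label{cor:kappa}
  Suppose that $\gamma$ has finitely many resonances and that $a$ has
  transcendence degree $\kappa\ge1$ over $L$. Then the largest finite
  value of $\ord_tP(a)$ with $\deg P\le d$ lies between two positive
  constant multiples of $d^\kappa$.
\end{Cor}

The factor $\chi$ in Theorem~\ref{thm:main} is also optimal
(see~\secref{sec:sharp}). The proof uses a compactness argument and
does not give a value for $C$.

\subsection{Synopsis}

\subsubsection{The approximating variety}

Suppose that Theorem~\ref{thm:main} fails, and take an ultraproduct of
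counterexamples. The first part of the argument does not involve the
differential equations. Starting from the divisor of $P$ on $Z$, we
intersect repeatedly with polynomials of degree $O(\bd)$ that are
small at $a$. We keep track of the proximity of the resulting cycles
to $a$ and of their degrees, as in \cite{nes:modular,bin:cycles}. This
produces a scale $\delta$, infinitely larger than $\chi$, and a
variety $W$ which does not contain $a$. At that scale $a$ looks like a
generic point of $W$ to all polynomials of degree $O(\bd)$. Moreover
$W$ has equations of degree $O(\bd)$ which are non-degenerate at $a$.

\subsubsection{The conormal module}

We then consider the differential polynomials $h$ whose order at
$\gamma$ is at least comparable to $\delta$. They may have degree
$O(\bd)$ in $Y$, but only bounded degree in the other derivatives;
this is why the other derivatives do not enter the estimate. We show
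that the leading part of $h(\gamma)$ is a linear function of the
linearization of $h$. These linearizations span a module over a ring
of differential operators. The Noetherian property of such rings
replaces the induction on dimension: it shows that among the
normalized leading parts there is one of least order $k$. This $k$ is
larger than $\chi$, and it must be a resonance, which is a
contradiction.

\subsubsection{Organization}

In~\secref{sec:cycles} we prove the required facts about cycles and
their equations. In~\secref{sec:approx} we construct the approximating
variety. In~\secref{sec:proof} we study the conormal module and prove
Theorem~\ref{thm:main}. Applications and examples are given
in~\secref{sec:applications}, and~\secref{sec:conclusion} contains
some concluding remarks. The appendix reviews earlier work and
compares it with ours.

\section{Cycles and their proximity to a point}
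\label{sec:cycles}

In this section $L$ is an algebraically closed field of characteristic
zero, and we fix $a\in L[[t]]^N$ and $\bd$. Varieties are closed
subvarieties of $\A^N$ defined over $L$, and $I(V)$ is the ideal of
$V$. We write $\deg$ for $\deg_\bd$. For $c\in\N$ put
\[
  \cL_c=\{h\in L[Y]:\deg_{Y_i}h\le c\,d_i\text{ for all }i\}.
\]
In the embedding which defines $\deg$, an element of $\cL_c$ is the
restriction of a polynomial of degree at most $c$. So if $V$ is
irreducible and $h\in\cL_c\setminus I(V)$, the Bezout theorem gives
\begin{equation}\label{eq:bezout}
  \deg\dv(h|_V)\le c\deg V .
\end{equation}

\subsection{Proximity of a cycle}

Let $\pi_0,\ldots,\pi_N$ be linear combinations of the non-constant
monomials in $\cL_1$, with independent indeterminates as coefficients.
Let $L'$ be an algebraic closure of the field generated over $L$ by
these coefficients. Let $\F$ be the algebraically closed field of
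Puiseux series in $t$ over $L'$, and $v$ its valuation. The valuation
of a vector is the least valuation of its entries. If $w\in\F^N$ and
$v(w)\ge0$ then
\begin{equation}\label{eq:lipschitz}
  v(h(a)-h(w))\ge v(a-w)\qquad\text{for all }h\in L'[Y].
\end{equation}

\begin{Def}
  Let $V$ be irreducible of dimension $k$. The map
  $\pi=(\pi_0,\ldots,\pi_k)$ is finite on $V$, and $\pi_*[V]$ is the
  divisor of a polynomial $f_V\in L'[T_0,\ldots,T_k]$. The
  \emph{proximity} of $V$ to $a$ is $\lambda(V)=v(f_V(\pi(a)))$. We
  extend $\lambda$ to effective cycles by additivity.
\end{Def}

By symmetry, any other $k+1$ of the $\pi_i$ give the same number. It
is a form of Nesterenko's order of an ideal \cite[Ch.~3]{np:book}. As
in \cite{bin:cycles}, we compute it branch by branch on a generic
section.

\begin{Lem}\label{lem:branches}
  Let $V$ be irreducible of dimension $k$ and degree $D$. There are
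  points $w_1,\ldots,w_D\in V(\F)$ with $v(w_i)\ge0$ such that
  \begin{equation}\label{eq:lambda-V}
    \lambda(V)=\sum_iv(a-w_i)
  \end{equation}
  and, if $k\ge1$, such that for every $h\in L[Y]\setminus I(V)$
  \begin{equation}\label{eq:lambda-h}
    \lambda(\dv(h|_V))=\sum_iv(h(w_i)).
  \end{equation}
\end{Lem}
\begin{proof}
  The generic projection $\pi'=(\pi_1,\ldots,\pi_k)\colon V\to\A^k$ is
  finite of degree $D$. Let
  $\Nm\colon L'[V]\to L'[T_1,\ldots,T_k]$ be its norm. It is the
  product of the $D$ embeddings of $L'[V]$ into the integral closure
  of $L'[T_1,\ldots,T_k]$ in a normal closure of $L'(V)$. Extend the
  evaluation at $\pi'(a)$ to a homomorphism from this integral closure
  to $\F$. Composing with the $D$ embeddings gives points
  $w_i\in V(\F)$ over $\pi'(a)$ with
  \[
    \Nm(h)(\pi'(a))=\prod_ih(w_i)\qquad\text{for all }h\in L'[V].
  \]
  Their coordinates are integral over $L'[[t]]$, so $v(w_i)\ge0$.

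  Up to a constant, $f_V$ is the characteristic polynomial of $\pi_0$
  with respect to $\pi'$. Hence
  $\lambda(V)=\sum v(\pi_0(a)-\pi_0(w_i))$. The Puiseux coefficients
  of $w_i$ are algebraic over the field generated by $L$ and the
  coefficients of $\pi'$, and the coefficients of $\pi_0$ are
  algebraically independent over that field. So there is no
  cancellation between the monomials of $\pi_0$, and
  $v(\pi_0(a)-\pi_0(w_i))=v(a-w_i)$. This proves~\eqref{eq:lambda-V}.

  Write $\dv(h|_V)=\sum n_j[V_j]$. By
  \cite[Proposition~1.4]{fulton} the divisor of $\Nm(h)$ is
  $\sum n_j\pi'_*[V_j]$. Since $V_j$ is defined over $L$ and has
  dimension $k-1$, we may use $\pi'$ to compute $\lambda(V_j)$. Thus
  $\sum n_j\lambda(V_j)=v(\Nm(h)(\pi'(a)))$, which
  is~\eqref{eq:lambda-h}.
\end{proof}

We fix such points for each $V$ and put $\delta(V)=\max_iv(a-w_i)$.
Then
\begin{equation}\label{eq:delta}
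  \delta(V)\ge\lambda(V)/\deg V .
\end{equation}
If $a\notin V$ then $\delta(V)$ is finite. If $a\in V$ then
$\lambda(V)=\infty$, so $a$ is one of the $w_i$,
and~\eqref{eq:lambda-h} gives
\begin{equation}\label{eq:start}
  \lambda(\dv(h|_V))\ge v(h(a)).
\end{equation}

The next lemma is the descent step (cf.
\cite[Ch.~3, Corollary~4.12]{np:book}).

\begin{Lem}\label{lem:descent}
  Let $V$ be irreducible with $a\notin V$ and $\lambda(V)>0$. Suppose
  that $h\in\cL_c\setminus I(V)$ satisfies $v(h(a))\ge\delta(V)/q$ for
  some $q\ge1$. Then there is an irreducible variety $V'\subsetneq V$
  with
  \[
    \frac{\lambda(V')}{\deg V'}\ge\frac1{qc}\cdot\frac{\lambda(V)}{\deg V}.
  \]
\end{Lem}
\begin{proof}
  By~\eqref{eq:lipschitz} we have $v(h(w_i))\ge v(a-w_i)/q$ for every
  $i$. If $V$ were a point then $h(w_1)$ would be a non-zero constant
  of positive valuation. So $\dim V\ge1$, and
  Lemma~\ref{lem:branches} gives $\lambda(\dv(h|_V))\ge\lambda(V)/q$.
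  In view of~\eqref{eq:bezout}, some component of this divisor is as
  required.
\end{proof}

\subsection{Equations of a component}

A component of a variety may occur in it with very high multiplicity.
The following lemma removes the multiplicity at the cost of a constant
factor in the degree. Results of this kind are known
\cite{bel,cp:regularity}; we include the short argument with
multiplier ideals.

\begin{Lem}\label{lem:reduced}
  Let $W$ be an irreducible component, of codimension $r\ge1$, of the
  zero set of a subset of $\cL_c$. Then there are
  $G_1,\ldots,G_r\in I(W)\cap\cL_{Nc+N+1}$ whose Jacobian matrix has
  an $r\times r$ minor which is not in $I(W)$.
\end{Lem}
\begin{proof}
  Let $X=({\mathbb P}^1)^N$ and let $H$ be the very ample divisor of
  multidegree $\bd$. The given polynomials are sections of $\cO(cH)$
  and generate an ideal sheaf $\fa$. We use the following consequence
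  of Nadel vanishing and Castelnuovo--Mumford regularity
  \cite[\S9.4]{laz}, valid over $L$ by the Lefschetz principle: for
  rational $c_0>0$ and an integer $l>c_0c+N$, the sheaf
  $\omega_X(lH)\otimes\cJ(\fa^{c_0})$ is generated by global sections.

  Localize at the generic point of $W$, where $\fa$ is primary to the
  maximal ideal, and let $c_0$ be the log canonical threshold of $\fa$
  there. Blowing up the maximal ideal shows that $c_0\le r\le N$. The
  localized multiplier ideal $\cJ(\fa^{c_0})$ is proper. On a log
  resolution it is defined by conditions of vanishing to order one,
  along divisors which lie over the closed point. It is therefore the
  maximal ideal. Taking $l=Nc+N+1$, we see that this maximal ideal is
  generated by elements of $\cL_l$. Some $r$ of them form a regular
  system of parameters, and in characteristic zero their differentials
  are independent at the generic point of $W$.
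\end{proof}

We also need a version of Tougeron's implicit function theorem
\cite{tougeron} which stays on a prescribed component.

\begin{Lem}\label{lem:hensel}
  Let $W$ be irreducible of codimension $r\ge1$. Let
  $G=(G_1,\ldots,G_r)$ be elements of $I(W)$, and $\Delta$ an
  $r\times r$ minor of their Jacobian matrix with
  $\rho=v(\Delta(a))<\infty$. Suppose that some $w\in W(\F)$ satisfies
  $v(a-w)>2\rho$. Then there is $\tilde w\in W(\F)$ with
  $v(\tilde w)\ge0$ and
  \[
    v(a-\tilde w)\ge v(G(a))-\rho.
  \]
\end{Lem}
\begin{proof}
  The coordinates of $w$ lie in a ring $\fo=L'[[t^{1/q}]]$. Write
  $Y=(Y',Y'')$, where $Y'$ are the $r$ variables corresponding to
  $\Delta$. Let $A$ and $B$ be the Jacobian matrices of $G$ at $w$
  with respect to $Y'$ and $Y''$. Then $\eta=\det A$ has valuation
  $\rho$. We have
  \begin{align*}
    G(w'+\eta X',w''+\eta^2X'')&=\eta AX'+\eta^2(BX''+Q)\\
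    &=\eta A\big(X'+\adj(A)(BX''+Q)\big),
  \end{align*}
  where $Q\in\fo[X',X'']^r$ has no constant or linear terms. By the
  formal implicit function theorem, the last factor vanishes for
  $X'=\psi(X'')$, with some $\psi\in\fo[[X'']]^r$ satisfying
  $\psi(0)=0$. The scheme $\{G=0\}$ is smooth of codimension $r$ at
  $w$, and so agrees with $W$ near $w$. Hence every element of $I(W)$
  vanishes identically on $(w'+\eta\psi(X''),w''+\eta^2X'')$.

  Substitute $X''=(a''-w'')/\eta^2$, which has positive valuation. We
  obtain $\tilde w\in W(\fo)$ with $\tilde w''=a''$ and
  $v(a-\tilde w)>\rho$. We may assume $\tilde w\ne a$. Expand $G(a)$
  at $\tilde w$ and multiply by the adjugate of the $Y'$-Jacobian at
  $\tilde w$. The result is $\Delta(\tilde w)(a'-\tilde w')$ plus
  terms of valuation at least $2v(a-\tilde w)$. Since
  $v(\Delta(\tilde w))=\rho$, it has valuation exactly
  $\rho+v(a-\tilde w)$. This number is therefore at least $v(G(a))$.
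\end{proof}

\section{The approximating variety}
\label{sec:approx}

Fix a non-principal ultrafilter on the set of indices $\nu\in\N$. A
statement about sequences is understood to hold for almost all $\nu$,
that is, on a set in the ultrafilter. We identify sequences which
agree for almost all $\nu$, and denote a sequence by omitting the
index. A bounded sequence of integers, such as the dimension of a
sequence of subvarieties of $\A^N$, is then an ordinary integer. For
sequences of non-negative rational numbers we write $x\ll x'$ if
$qx<x'$ for every $q\in\N$.

Let $N$ be fixed and let $L_\nu,a_\nu,\bd_\nu$ be as
in~\secref{sec:cycles}. Denote by $\cA$ the ring of sequences $h$ such
that $h\in\cL_c$ for some $c\in\N$ independent of $\nu$. It contains
$Y_1,\ldots,Y_N$ and is closed under the derivations
$\partial/\partial Y_i$.

\begin{Prop}\label{prop:approx}
  Let $Z$ be a sequence of irreducible varieties containing $a$, let
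  $P\in\cL_1$, and let $\chi$ be a sequence of positive integers.
  Suppose that $P(a)\ne0$ and $\chi\deg Z\ll v(P(a))$. Then there is
  $\delta\gg\chi$ such that the ideal
  \[
    I=\{h\in\cA: v(h(a))\ge\delta/q\text{ for some }q\in\N\}
  \]
  contains elements $G_1,\ldots,G_r$, $r\ge1$, with the following
  properties.
  \begin{enumerate}
  \item Some $r\times r$ minor $\Delta$ of their Jacobian matrix is
    not in $I$.
  \item Not all $G_i(a)$ are zero. We write $\mu=v(G(a))$.
  \item For every $g\in I$ there are $A_i,f\in\cA$ with
    \[
      \Delta g=\sum_iA_iG_i+f,\qquad v(f(a))\ge\tfrac32\mu,\qquad
      \frac{\partial f}{\partial Y_1},\ldots,\frac{\partial f}{\partial Y_N}\in I.
    \]
  \end{enumerate}
\end{Prop}
\begin{proof}
  Call a sequence $V$ of irreducible varieties \emph{admissible} if
  $P$ vanishes on $V$ and $\lambda(V)\gg\chi\deg V$. Such sequences
  exist. Indeed $\dim Z\ge1$, as otherwise $P(a)$ would be a non-zero
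  constant. By~\eqref{eq:bezout} and~\eqref{eq:start}, some component
  $V$ of $\dv(P|_Z)$ satisfies $\lambda(V)/\deg V\ge v(P(a))/\deg Z$.

  Choose an admissible $V$ of least dimension. Note that $a\notin V$,
  and put $\delta=\delta(V)$. By~\eqref{eq:delta} we have
  $\delta\gg\chi$. Let $w\in V(\F)$ satisfy $v(a-w)=\delta$. An
  element of $\cA$ which vanishes on $V$ lies in $I$,
  by~\eqref{eq:lipschitz}. Conversely every element of $I$ vanishes on
  $V$, since otherwise Lemma~\ref{lem:descent} would give an
  admissible sequence of smaller dimension.

  The variety $V$ need not be a component of a set defined by elements
  of $\cA$, so we enlarge it. Among the sequences of irreducible
  varieties $W\supset V$ on which every element of $I$ vanishes,
  choose one of largest dimension. Then
  \begin{equation}\label{eq:I-is-IW}
    I=\{h\in\cA: h\in I(W)\}.
  \end{equation}
  Let $X_{c,\nu}$ be the zero set of $I(W_\nu)\cap\cL_c$. We claim
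  that for some $c\in\N$, the variety $W_\nu$ is a component of
  $X_{c,\nu}$ for almost all $\nu$. Suppose not. Let $c_\nu$ be the
  largest $c\le\nu$ for which $W_\nu$ is not a component of
  $X_{c,\nu}$, and let $W'_\nu$ be a component of $X_{c_\nu,\nu}$
  which strictly contains $W_\nu$. For every fixed $c$ we have
  $c_\nu\ge c$ for almost all $\nu$. Hence every element of $I$
  vanishes on $W'$, contrary to the choice of $W$. This proves the
  claim.

  As $P\in I$, the codimension $r$ of $W$ is positive.
  Lemma~\ref{lem:reduced} and~\eqref{eq:I-is-IW} now give
  $G_1,\ldots,G_r\in I$ satisfying~(1). Put $\rho=v(\Delta(a))$, so
  that $\rho\ll\delta$. Since $w$ lies on $W$, Lemma~\ref{lem:hensel}
  gives $\tilde w\in W(\F)$ with $v(a-\tilde w)\ge\mu-\rho$. We have
  $P(\tilde w)=0\ne P(a)$, so $\tilde w\ne a$. This proves~(2).

  Let $g\in I$. At the generic point of $W$, the differential of $g$
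  is a linear combination of the differentials of the $G_i$. By
  Cramer's rule the coefficients are $A_i/\Delta$, where $A_i\in\cA$
  is obtained from $\Delta$ by replacing $G_i$ with $g$. Therefore
  $f=\Delta g-\sum A_iG_i$ vanishes on $W$ together with its first
  derivatives. These derivatives lie in $I$ by~\eqref{eq:I-is-IW}, and
  the Taylor expansion at $\tilde w$ gives $v(f(a))\ge2(\mu-\rho)$.
  Finally $\rho\ll\mu$, because $G_i\in I$. This proves~(3).
\end{proof}

\section{The multiplicity estimate}
\label{sec:proof}

\subsection{Reductions}

We first put the data of Theorem~\ref{thm:main} in a convenient form.
The changes below preserve $\chi$ and replace $b$ by a number
depending only on $b$.

We may enlarge $L$, replacing $Z$ by a component which contains $a$.
This creates no resonances. So we assume that $L$ is
\emph{differentially closed}: every finite system of differential
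polynomial equations and inequations over $L$ which is solvable in an
extension is solvable in $L$. Every differential field has such an
extension, and these fields form an elementary class \cite{mcgrail}.
In particular the class is closed under ultraproducts. Its members are
algebraically closed.

Next we add an unknown $\tau$, with the equation $\partial_0\tau=\tau$
and the solution $\tau=t$, and replace $t$ by $\tau$ in the $F_i$ and
the $y_j$. Applying $\partial_0$ to $F_i(\gamma)=0$ gives
\[
  t\,\frac{\partial F_i}{\partial t}(\gamma)
  =-\sum_{j,\alpha}\frac{\partial F_i}{\partial u_{j,\alpha}}(\gamma)\,
  \partial_0\partial^\alpha\gamma_j .
\]
As $\partial_0\partial^\alpha\gamma_j$ is divisible by $t$, the number
$\sigma(F_i)$ does not change. For $k>1$ the new indicial equation
forces the $\tau$-component of $w$ to vanish, and the other equations
then reduce to~\eqref{eq:indicial}. Finally we add unknowns
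$Y_1,\ldots,Y_N$ with the equations $Y_j-y_j=0$. These have
$\sigma=0$, and their indicial equations express the new components of
$w$ in terms of the old ones.

After renaming the unknowns, we may thus assume that the $F_i$ do not
involve $t$ and that $y_j=Y_j=u_j$ for $j\le N$.

Suppose now that the theorem fails for some format. Then there is a
sequence of data as above, with $m,n,p,N$ fixed and with the $F_i$ of
bounded order and degree, such that $P(a)\neq0$ and
$\chi\deg Z\ll v(P(a))$. We fix $\delta,I,G_i,\Delta,\mu$ as in
Proposition~\ref{prop:approx}. The rest of this section derives a
contradiction.

\subsection{The conormal module}

Let $\cO$ be the ultraproduct of the rings $L_\nu[[t]]$. It is a
valuation ring, whose valuation $v$ takes values in the ultrapower of
$\Z$. Its maximal ideal is $t\cO$, and its residue field $\bL$ is the
ultraproduct of the $L_\nu$. The derivations
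$\partial_0,\ldots,\partial_m$ act on $\cO$ and do not decrease $v$.
Hence they preserve every ideal of $\cO$. Consider the prime ideal
\[
  \fp=\{x\in\cO: v(x)\ge\delta/q\text{ for some }q\in\N\}.
\]
It does not contain $t^\chi$. The localization $\cO_\fp$ is a
valuation ring with maximal ideal $\fp$. We put
\[
  K=\cO_\fp/\fp,\qquad K^\circ=\cO/\fp.
\]
Then $K^\circ$ is a valuation ring of the field $K$, with maximal
ideal $tK^\circ$ and residue field $\bL$. Let
$\cD,\cD^\circ,\bar\cD$ be the rings of differential operators in
$\partial_0,\ldots,\partial_m$ with coefficients in $K,K^\circ,\bL$
respectively. Thus $\bar\cD=\cD^\circ/t\cD^\circ$. Since $\partial_0$
vanishes on $\bL$, it is central in $\bar\cD$. A subscript $s$ denotes
the operators of order at most $s$, and all modules are left modules.

For $s\in\N$ let $z$ be the list of the variables $u_{j,\alpha}$ with
$|\alpha|\le s$, other than $Y_1,\ldots,Y_N$, and put $\cR_s=\cA[z]$.
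We regard its elements as sequences of differential polynomials. Then
$\partial_i\cR_s\subset\cR_{s+1}$, and evaluation at $\gamma$ is a
homomorphism $\cR_s\to\cO$ commuting with the $\partial_i$. Put
\[
  J_s=\{h\in\cR_s:h(\gamma)\in\fp\}.
\]
This is a prime ideal, with $J_s\cap\cA=I$ and
$\partial_iJ_s\subset J_{s+1}$. For $h\in\cR_s$ let $dh\in\cD_s^n$ be
the linearization $\ell_h$ with its coefficients reduced modulo $\fp$.
The map $d$ satisfies the Leibniz rule, and the chain rule gives
\begin{equation}\label{eq:commute}
  d(\partial_ih)=\partial_i\cdot dh .
\end{equation}

Let $\cN_s\subset\cD_s^n$ be the $K$-span of the $dh$ with $h\in J_s$.
By~\eqref{eq:commute} we have $\partial_i\cN_s\subset\cN_{s+1}$. We
call the $\cD$-module $\cN=\bigcup_s\cN_s$ the \emph{conormal module}.
Let $E_s\subset\fp$ be the ideal of $\cO_\fp$ generated by the values
$h(\gamma)$ with $h\in J_s$.

\begin{Lem}\label{lem:first-order}
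  The ideal $E_s$ is principal and non-zero. There is a surjective
  $K$-linear map $\theta_s\colon\cN_s\to E_s/\fp E_s$ such that
  $\theta_s(dh)=h(\gamma)$ for all $h\in J_s$.
\end{Lem}
\begin{proof}
  Let $K_I$ be the fraction field of $\cA/I$. The ideal $J_s$
  determines a prime ideal $\fq$ of the polynomial ring $K_I[z]$. By
  the Jacobian criterion in characteristic zero, there are finitely
  many $H_l\in J_s$ which generate the maximal ideal of $K_I[z]_\fq$
  and whose $z$-gradients are linearly independent modulo $\fq$. As
  the $G_i$ do not involve $z$ and $\Delta\notin I$, the vectors
  $dG_i,dH_l$ are linearly independent over $K$. Let $\varepsilon_s$
  be an element of least valuation among the $G_i(\gamma)$ and the
  $H_l(\gamma)$. Then $v(\varepsilon_s)\le\mu$.

  Let $h\in J_s$. Clearing denominators, we find
  $S\in\cR_s\setminus J_s$ such that $Sh$ lies in the ideal generated
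  by the $H_l$ and $I$. Applying Proposition~\ref{prop:approx}(3) to
  the coefficient of each monomial in $z$, we obtain
  \begin{equation}\label{eq:expansion}
    \Delta Sh=\sum_iA_iG_i+\sum_lB_lH_l+f,
    \qquad df=0,\quad v(f(\gamma))\ge\tfrac32\mu,
  \end{equation}
  with $A_i,B_l,f\in\cR_s$. Here $(\Delta S)(\gamma)$ is a unit of
  $\cO_\fp$ and $f(\gamma)\in\fp\varepsilon_s$. It follows that $E_s$
  is generated by $\varepsilon_s$.

  Suppose in addition that $dh=0$. Applying $d$
  to~\eqref{eq:expansion} gives
  \[
    \sum_iA_i(\gamma)\,dG_i+\sum_lB_l(\gamma)\,dH_l=0.
  \]
  By linear independence, all $A_i(\gamma)$ and $B_l(\gamma)$ lie in
  $\fp$. Evaluating~\eqref{eq:expansion} at $\gamma$ we conclude that
  \begin{equation}\label{eq:second-order}
    h\in J_s,\quad dh=0\quad\Longrightarrow\quad h(\gamma)\in\fp E_s .
  \end{equation}

  To see that $\theta_s$ is well defined, let $h_1,\ldots,h_q\in J_s$.
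  The entries of the $dh_i$ lie in the image of $\cR_s$ in $K$. So the
  $K$-linear relations among them are spanned by relations
  $\sum C_i(\gamma)\,dh_i=0$ with $C_i\in\cR_s$. For such a relation
  $h=\sum C_ih_i$ satisfies $dh=0$, and~\eqref{eq:second-order} gives
  $\sum C_i(\gamma)h_i(\gamma)\in\fp E_s$, as required. Surjectivity
  is clear from the definition of $E_s$.
\end{proof}

\subsection{Stabilization}

Put $\Lambda_s=\cN_s\cap(\cD^\circ)^n$ and
$\Lambda=\cN\cap(\cD^\circ)^n=\bigcup_s\Lambda_s$. The ring
$\cD^\circ$ need not be Noetherian, but $\Lambda$ is finitely
generated nonetheless.

\begin{Lem}\label{lem:stable}
  The $\cD^\circ$-module $\Lambda$ is finitely generated. For all
  large $s$ the ideal $E_s$ equals a fixed ideal $E$, and the maps
  $\theta_s$ combine to a surjective homomorphism of $\cD$-modules
  $\theta\colon\cN\to E/\fp E$.
\end{Lem}
\begin{proof}
  The quotient $(\cD_s^\circ)^n/\Lambda_s$ is a finitely generated
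  torsion-free module over the valuation ring $K^\circ$, so it is
  free. Hence $\Lambda_s$ is finitely generated over $K^\circ$, and
  $\bar\Lambda_s=\Lambda_s/t\Lambda_s$ embeds in $\bar\cD_s^n$. We
  have $\bar\Lambda_s\subset\bar\Lambda_{s+1}$ and
  $\partial_i\bar\Lambda_s\subset\bar\Lambda_{s+1}$. Thus
  $\bigoplus\bar\Lambda_sT^s$ is a graded submodule of a free module
  of rank $n$ over the Rees ring $\bigoplus\bar\cD_sT^s$. This ring is
  an iterated Ore extension of $\bL[T]$, so it is Noetherian. Hence
  $\bar\Lambda_{s+1}=\bar\Lambda_s+\sum_i\partial_i\bar\Lambda_s$ for
  all $s\ge s_0$, for some $s_0\in\N$. By Nakayama's lemma over
  $K^\circ$,
  \begin{equation}\label{eq:generated}
    \Lambda_{s+1}=\Lambda_s+\sum_{i=0}^m\partial_i\Lambda_s,\qquad s\ge s_0.
  \end{equation}
  So $\Lambda$ is generated by $\Lambda_{s_0}$.

  By~\eqref{eq:commute} and~\eqref{eq:generated}, for $s\ge s_0$ the
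  space $\cN_{s+1}$ is spanned by the vectors $dh$ and
  $d(\partial_ih)$ with $h\in J_s$. The values $h(\gamma)$ and
  $\partial_i(h(\gamma))$ lie in $E_s$. As $\theta_{s+1}$ is
  surjective we get $E_{s+1}=E_s+\fp E_{s+1}$, and as $E_{s+1}$ is
  principal this gives $E_{s+1}=E_s$. The maps $\theta_s$ with
  $s\ge s_0$ then extend one another. Their union commutes with the
  $\partial_i$ by~\eqref{eq:commute} and the Leibniz rule.
\end{proof}

\subsection{The indicial module}

Let $\Sigma\subset\bar\cD^n$ be the submodule generated by
$\ini(F_1),\ldots,\ini(F_p)$, and put $\cM=\bar\cD^n/\Sigma$. A
sequence of integers $k$ defines a constant of $\bL$, so that
$\partial_0-k$ is central in $\bar\cD$.

\begin{Lem}\label{lem:indicial}
  If $k>\chi$ then $\partial_0-k$ is surjective on every submodule of
  $\cM$.
\end{Lem}
\begin{proof}
  Write $\phi=\partial_0-k$. The quotient $\cM/\phi\cM$ is a vector
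  space over $\bL$ on which $\partial_1,\ldots,\partial_m$ act. They
  extend to commuting derivations of its symmetric algebra, and then
  of the fraction field of that algebra. In this field the images of
  $e_1,\ldots,e_n$ solve the indicial system~\eqref{eq:indicial}.
  Suppose that $\cM/\phi\cM\ne0$. Then this solution is non-zero. As
  $\bL$ is differentially closed, there is a non-zero solution in
  $\bL$. So $k_\nu$ is a resonance of $\gamma_\nu$ for almost all
  $\nu$, contrary to $k>\chi$.

  Thus $\phi$ is a surjective endomorphism of the Noetherian module
  $\cM$, hence an automorphism. For any submodule $\cM'$ the chain
  $\cM'\subset\phi^{-1}\cM'\subset\phi^{-2}\cM'\subset\cdots$
  stabilizes. Applying a power of $\phi$ gives $\phi\cM'=\cM'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Lemma~\ref{lem:stable}, $Q=\theta(\Lambda)$ is a finitely
  generated $\cD^\circ$-submodule of $E/\fp E$. It is non-zero because
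  $\Lambda$ spans $\cN$ over $K$. Represent its generators by elements
  of $E$, let $\varepsilon$ be one of least valuation, and put
  $k=v(\varepsilon)$. The ideal $\varepsilon\cO$ contains the other
  representatives and is preserved by the derivations. Hence
  $\varepsilon\notin\fp E$, and
  \[
    Q=\varepsilon\cO/\varepsilon\fp,\qquad
    Q/tQ=\varepsilon\cO/t\varepsilon\cO\ne0.
  \]
  The operator $\partial_0=t\,\partial/\partial t$ acts on $Q/tQ$ as
  multiplication by $k$. Since $\varepsilon\in\fp$ and
  $\delta\gg\chi$, we have $k>\chi$.

  The module $\bar\Lambda=\Lambda/t\Lambda$ is a submodule of
  $\bar\cD^n$, and $\theta$ induces a surjection of $\bar\cD$-modules
  $\bar\Lambda\to Q/tQ$. For large $s$ we have $F_i\in J_s$, and
  $\theta(dF_i)=F_i(\gamma)=0$. As $\sigma(F_i)\le\chi$, the element
  $t^{\sigma(F_i)}$ is invertible in $K$. So $t^{-\sigma(F_i)}dF_i$
  belongs to $\Lambda$ and is killed by $\theta$. Its image in
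  $\bar\Lambda$ is $\ini(F_i)$. It follows that $Q/tQ$ is a quotient
  of the submodule $\bar\Lambda/\Sigma$ of $\cM$.

  By Lemma~\ref{lem:indicial}, the operator $\partial_0-k$ is then
  surjective on $Q/tQ$. But it is zero on $Q/tQ$, and $Q/tQ\ne0$. This
  contradiction proves the theorem.
\end{proof}

\section{Applications and examples}
\label{sec:applications}

In~\secref{sec:chains}--\secref{sec:bernstein} we consider the
evolution system~\eqref{eq:evolution}, and differential polynomials
involve only $\partial_1,\ldots,\partial_m$. Let $\xi$ be the
$L$-linear derivation which commutes with
$\partial_1,\ldots,\partial_m$ and satisfies $\xi t=1$ and
$\xi u_j=\xi_j$. For every $\varphi\in L^n$ there is a unique solution
$\gamma$ with Cauchy data $\varphi$, and
\begin{equation}\label{eq:taylor}
  h(\gamma)=\sum_{k\ge0}\frac{t^k}{k!}\,(\xi^kh)\big|_{t=0,\,u=\varphi}
\end{equation}
for every differential polynomial $h$.

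\subsection{Chains of differential ideals}
\label{sec:chains}

By the Ritt--Raudenbush basis theorem, finitely many of the conditions
$\xi^kP=0$ imply all the others. We can now say how many.

\begin{Cor}
  Suppose that the $\xi_j$ do not involve $t$. Let $P$ be a polynomial
  of degree at most $d$ in $N$ of the derivatives of the unknowns.
  Then the radical differential ideal generated by the $\xi^kP$ with
  $k\le Cd^N$ contains $\xi^kP$ for all $k$. Here $C$ depends only on
  the format.
\end{Cor}
\begin{proof}
  A radical differential ideal is an intersection of prime
  differential ideals. Let $\fq$ be one of these primes. Take the
  fraction field of the quotient by $\fq$ as the field of
  coefficients, and the image of $u$ as $\varphi$.
  By~\eqref{eq:taylor} we have $\ord_tP(\gamma)>Cd^N$. So
  $P(\gamma)=0$ by Theorem~\ref{thm:evolution}, and $\xi^kP\in\fq$ for
  all $k$.
\end{proof}

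\subsection{Multiplicity at a point}

For arbitrary Cauchy data there is no bound on the multiplicity at a
point, as one sees from $\partial u/\partial t=0$ with lacunary data.
There is one when the data are Noetherian functions. Suppose that the
$\xi_j$ and $y_j$ have coefficients in $\C[x]$. Let
$S\subset\C[[x]]$ be a finitely generated $\C[x]$-algebra closed under
$\partial_1,\ldots,\partial_m$, and let $\varrho$ be its transcendence
degree over $\C[x]$. For polynomial or rational data one can take
$\varrho=0$. We write $\mult_0$ for the order of a power series at the
origin, in all its variables.

\begin{Cor}\label{cor:point}
  Let $\varphi\in S^n$. If $P\in\C[x,Y]$ has degree at most $d$ and
  $P(x,a)\ne0$, then
  \[
    \mult_0P(x,a)=O\big(d^{N(\varrho+1)}\big),
  \]
  with a constant independent of $P$ and $d$.
\end{Cor}
\begin{proof}
  Let $k=\ord_tP(x,a)$. By Theorem~\ref{thm:evolution}, applied over
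  the fraction field of $\C[[x]]$, we have $k=O(d^N)$. Let $g\in S$ be
  the coefficient of $t^k$, so that $\mult_0P(x,a)\le k+\mult_0g$.

  Give the variables $x_i,t$ weight $1$ and the variable
  $u_{j,\alpha}$ weight $1+|\alpha|$. Each of $\xi,\partial_i$ raises
  the weight of a polynomial by a bounded amount, so $\xi^kP(x,y)$ has
  weight $O(d+k)$. Fix generators $s_1,\ldots,s_q$ of $S$ over $\C$.
  Then $\partial^\alpha\varphi_j$ is a polynomial of degree
  $O(1+|\alpha|)$ in them. By~\eqref{eq:taylor}, $g$ is a polynomial
  of degree $O(d+k)=O(d^N)$ in $s_1,\ldots,s_q$.

  Let $\zeta_1,\ldots,\zeta_m$ be indeterminates, so that
  $\mult_0g=\ord_tg(t\zeta)$. The series $s_l(t\zeta)$ solve a
  polynomial system of ordinary differential equations over
  $\C(\zeta)$, and have transcendence degree at most $\varrho+1$ over
  this field. Theorem~\ref{thm:main}, applied to that system with $Z$
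  the Zariski closure of the solution, gives
  $\mult_0g=O(d^{N(\varrho+1)})$.
\end{proof}

\subsection{Bernstein inequalities}
\label{sec:bernstein}

Over a number field, a multiplicity estimate can be combined with
Liouville's inequality to bound the growth of a function. For
trajectories of vector fields this is done in \cite{bin:zero}.

\begin{Cor}
  Suppose that the $\xi_j$ and $y_j$ have coefficients in $\bar\Q[x]$
  and that $\varphi\in\bar\Q[x]^n$. Let $B'\subset B$ be closed
  polydiscs centered at the origin, and suppose that $\gamma$
  converges in a neighborhood of $B$. Then for every $P\in\C[x,Y]$ of
  degree at most $d$,
  \[
    \max_B|P(x,a)|\le e^{O(d^{3N+m})}\max_{B'}|P(x,a)|.
  \]
\end{Cor}
\begin{proof}
  Choose monomials $f_1,\ldots,f_q$ in $x,a$ which form a basis of the
  space of all the functions $P(x,a)$. Then $q=O(d^{N+m})$. By
  Corollary~\ref{cor:point} there is $M$ with $d\le M=O(d^N)$ such
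  that the matrix of derivatives of the $f_i$ at the origin, up to
  order $M$, has rank $q$.

  Each entry is obtained by applying at most $M$ of the derivations
  $\xi,\partial_i$ to a monomial in $x,y$, and evaluating on the jet
  of $\varphi$ at the origin. All the intermediate polynomials have
  weight $O(M)$. So each derivation multiplies the sum of the absolute
  values of the coefficients by at most $e^{O(M)}$, in every complex
  embedding. Thus the entries lie in a fixed number field, and their
  conjugates and a common denominator are bounded by $e^{O(M^2)}$. By
  Liouville's inequality a non-zero $q\times q$ minor has absolute
  value at least $e^{-O(qM^2)}$.

  Let $f=\sum c_if_i$. Cramer's rule and the Cauchy estimates give
  $\max|c_i|\le e^{O(qM^2)}\max_{B'}|f|$. On the other hand
  $\max_B|f|\le qe^{O(d)}\max|c_i|$.
\end{proof}

\subsection{Singular hypersurfaces}
\label{sec:singular}

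Suppose that $p=n$ and that the $\ini(F_i)$ involve only $\partial_0$,
as for the Fuchsian equations of Baouendi and Goulaouic \cite{bg}.
Then~\eqref{eq:indicial} is given by a matrix over $L[k]$. If its
determinant is not identically zero, there are finitely many
resonances and Corollary~\ref{cor:kappa} applies. When $m=0$, any
tuple of differentially algebraic series solves a system of this kind:
take for each series an equation of least total degree, whose
linearization is then non-zero.

As an example with $m=1$, consider the Korteweg--de Vries equation
$U_T+6UU_X+U_{XXX}=0$ near a movable polar curve $X=\psi(T)$, as in
\cite{wtc}. Put $x=T$, $t=X-\psi(T)$ and $U=u/t^2$, where
$u|_{t=0}=-2$. The equation becomes $F=0$ with
\[
  F=(\partial_0-2)(\partial_0-3)(\partial_0-4)u
  +(6u-\psi't^2)(\partial_0-2)u+t^3\partial_1u .
\]
One finds $\sigma(F)=0$ and
$\ini(F)=(\partial_0+1)(\partial_0-4)(\partial_0-6)e_1$. So our
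resonances are the classical ones, $4$ and $6$, and
Theorem~\ref{thm:main} holds with $\chi=6$. The estimate is uniform in
the three arbitrary functions on which the expansion depends.

\subsection{Sharpness}
\label{sec:sharp}

Let $\beta_2,\ldots,\beta_N\in\C$ be linearly independent over $\Q$.
The system
\[
  \partial_0u_1=\chi u_1,\qquad
  \partial_0u_j=\chi\beta_ju_1u_j,\quad j=2,\ldots,N,
\]
has a format independent of $\chi$. It has the solution
$\gamma=(t^\chi,e^{\beta_2t^\chi},\ldots,e^{\beta_Nt^\chi})$, whose
only resonance is $\chi$. The components of $\gamma$ are algebraically
independent power series in $t^\chi$. As in Remark~\ref{rem:lower},
some $P$ with $\deg_{Y_i}P\le d_i$ satisfies
\[
  \chi\,d_1\cdots d_N\le\ord_tP(\gamma)<\infty.
\]
Thus the bound of Theorem~\ref{thm:main} for $Z=\A^N$ is attained up
to the constant, simultaneously in $\chi$ and in all the degrees.

\section{Concluding remarks}
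\label{sec:conclusion}

We have determined the dependence of the multiplicity on the degrees
and on the resonances, but not on the format. For vector fields the
constant grows singly exponentially with the dimension
\cite{gabrielov,bin:morse,bin:cycles}. An explicit value of $C$ for
partial differential equations would seem to require, among other
things, a bound for the index $s_0$ in Lemma~\ref{lem:stable}.

We make no claim of optimality for Corollary~\ref{cor:point}. When $x$
and $a$ are algebraically independent, counting coefficients gives
only a lower bound of order $d^{(N+m)/(m+1)}$ for the multiplicity at
a point. It would be interesting to know for which equations and
Cauchy data this is the true order.

\appendix
\section{A review of earlier work}

\subsection{Finite-dimensional systems}

Multiplicity estimates for non-linear ordinary differential equations
were proved by Brownawell and Masser \cite{bm}, with a view to
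transcendental number theory. Nesterenko obtained the optimal exponent
at non-singular points \cite{nes:nonlinear}. He later extended it to
singular points under the D-property, a bound on the contact of the
trajectory with invariant varieties \cite{nes:modular}. Gabrielov
\cite{gabrielov} gave a uniform bound at non-singular points which is
singly exponential in the dimension. Binyamini
\cite{bin:morse,bin:cycles} combined the two features and gave
estimates in terms of Newton polytopes. An archimedean analog of
Nesterenko's theorem has recently been proved by Binyamini and Salant
\cite{bs}. In several variables, Gabrielov and Khovanskii \cite{gk}
bounded the multiplicities of intersections of Noetherian functions.
In all of these results the solution and its derivatives generate a
field of finite transcendence degree.

\subsection{Zero tests}

In computer algebra, a multiplicity estimate bounds the number of
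terms of a series that must be computed in order to recognize zero.
Van der Hoeven and Shackell \cite{hs} gave such bounds for ordinary
equations. The indicial polynomial of the linearization is a standard
tool in zero tests, see for instance \cite{cfh}. For partial
differential equations several natural problems are undecidable
\cite{dl}. Equality tests were nevertheless given by P\'eladan-Germa
\cite{pg}, including for some systems with data on a hyperplane, and
by Boreale \cite{boreale}. We are not aware of a polynomial bound for
orders of vanishing in this literature. The general bounds extracted
from the Ritt--Raudenbush theorem by Simmons and Towsner \cite{st} are
not primitive recursive.

\subsection{Comparison of the methods}

In \cite{nes:modular,bin:cycles} one cuts a cycle with derivatives of
a polynomial of minimal degree in its ideal. The process ends at a
point or inside an invariant variety, and the second case is handled
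by the D-property. From these papers we use the proximity of a cycle,
its computation along branches, and the measurement of degrees by a
polytope. Our descent, however, takes place only in the variables on
which $P$ depends, and does not use the differential equations. They
enter afterwards, through their linearization, and so the condition on
invariant varieties is replaced by a condition on resonances. The use
of ultraproducts to obtain uniform bounds in polynomial rings follows
van den Dries and Schmidt \cite{vdds}.

\begin{thebibliography}{99}

\bibitem{bg} M.~S. Baouendi and C.~Goulaouic, \emph{Cauchy problems
    with characteristic initial hypersurface}, Comm. Pure Appl. Math.
  \textbf{26} (1973).

\bibitem{bel} A.~Bertram, L.~Ein and R.~Lazarsfeld, \emph{Vanishing
    theorems, a theorem of Severi, and the equations defining
    projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991).

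\bibitem{bin:cycles} G.~Binyamini, \emph{Multiplicity estimates,
    analytic cycles and Newton polytopes}, arXiv preprint, 2014.

\bibitem{bin:morse} G.~Binyamini, \emph{Multiplicity estimates: a
    Morse-theoretic approach}, Duke Math. J. \textbf{165} (2016).

\bibitem{bin:zero} G.~Binyamini, \emph{Zero counting and invariant
    sets of differential equations}, Int. Math. Res. Not. (2019).

\bibitem{bs} G.~Binyamini and Y.~Salant, \emph{Sharp zero estimates
    for trajectories of polynomial vector fields}, arXiv:2609.24148.

\bibitem{boreale} M.~Boreale, \emph{On the coalgebra of partial
    differential equations}, MFCS 2019, LIPIcs, article 24.

\bibitem{bm} W.~D. Brownawell and D.~W. Masser, \emph{Multiplicity
    estimates for analytic functions II}, Duke Math. J. \textbf{47}
  (1980).

\bibitem{cp:regularity} M.~Chardin and P.~Philippon,
  \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom.
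  \textbf{8} (1999).

\bibitem{cfh} S.~Chen, H.~Fang and J.~van der Hoeven, \emph{A
    zero-test for D-algebraic transseries}, arXiv:2602.01188.

\bibitem{dl} J.~Denef and L.~Lipshitz, \emph{Power series solutions of
    algebraic differential equations}, Math. Ann. \textbf{267} (1984).

\bibitem{vdds} L.~van den Dries and K.~Schmidt, \emph{Bounds in the
    theory of polynomial rings over fields. A nonstandard approach},
  Invent. Math. \textbf{76} (1984).

\bibitem{fulton} W.~Fulton, \emph{Intersection theory}, 2nd ed.,
  Springer, 1998.

\bibitem{gabrielov} A.~Gabrielov, \emph{Multiplicity of a zero of an
    analytic function on a trajectory of a vector field}, The
  Arnoldfest, Fields Inst. Commun. \textbf{24}, Amer. Math. Soc.,
  1999.

\bibitem{gk} A.~Gabrielov and A.~Khovanskii, \emph{Multiplicity of a
    Noetherian intersection}, Geometry of differential equations,
  Amer. Math. Soc. Transl. Ser. 2, \textbf{186}, 1998.

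\bibitem{hs} J.~van der Hoeven and J.~Shackell, \emph{Complexity
    bounds for zero-test algorithms}, J. Symbolic Comput. \textbf{41}
  (2006).

\bibitem{laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry
    II}, Springer, 2004.

\bibitem{mcgrail} T.~McGrail, \emph{The model theory of differential
    fields with finitely many commuting derivations}, J. Symbolic
  Logic \textbf{65} (2000).

\bibitem{nes:nonlinear} Yu.~V. Nesterenko, \emph{Estimates for the
    number of zeros of certain functions}, New advances in
  transcendence theory (Durham, 1986), Cambridge Univ. Press, 1988.

\bibitem{nes:modular} Yu.~V. Nesterenko, \emph{Modular functions and
    transcendence questions}, Sb. Math. \textbf{187} (1996).

\bibitem{np:book} Yu.~V. Nesterenko and P.~Philippon (eds.),
  \emph{Introduction to algebraic independence theory}, Lecture Notes
  in Math. \textbf{1752}, Springer, 2001.

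\bibitem{pg} A.~P\'eladan-Germa, \emph{Testing equality in
    differential ring extensions defined by PDE's and limit
    conditions}, Appl. Algebra Engrg. Comm. Comput. \textbf{13}
  (2002).

\bibitem{st} W.~Simmons and H.~Towsner, \emph{Proof mining and
    effective bounds in differential polynomial rings},
  arXiv:1609.07509.

\bibitem{tougeron} J.-C. Tougeron, \emph{Id\'eaux de fonctions
    diff\'erentiables}, Springer, 1972.

\bibitem{wtc} J.~Weiss, M.~Tabor and G.~Carnevale, \emph{The
    Painlev\'e property for partial differential equations}, J. Math.
  Phys. \textbf{24} (1983).

\end{thebibliography}

\end{document}
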